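\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title[Baum--Connes for finite wreath products]{The Baum--Connes conjecture for finite wreath products of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\id}{id}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Tn}{\mathrm{T}_n}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\BCw}{\mathrm{BC}^{\mathrm{wr}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prps}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmpl}[theorem]{Example}
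\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for the wreath products $G \wr S_n$ of a hyperbolic group $G$. More generally, we prove it for any countable group which acts properly on a finite product of hyperbolic graphs of bounded valence, possibly permuting the factors. We deduce the conjecture for all groups built from hyperbolic groups and groups with the Haagerup property by arbitrary extensions, subgroups, overgroups of finite index, increasing unions and actions on trees. The proof applies an explicit $S_n$-invariant tensor power of Kasparov cycles to Lafforgue's homotopy through non-unitary representations.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the behaviour of the Baum--Connes conjecture under group extensions. A countable group $G$ satisfies the conjecture \emph{with coefficients} if the assembly map
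\begin{equation}
\label{eqn-assembly}
\mu_A \colon K^{\mathrm{top}}_*(G;A) \rightarrow K_*(A \rtimes_r G)
\end{equation}
is bijective for every separable $G$-$C^*$-algebra $A$ \cite{BCH}. We write $\BC$ for the class of such groups. It does not contain all groups \cite{HLS}. It does contain the groups with the Haagerup property, by a theorem of Higson and Kasparov \cite{HK}, and the hyperbolic groups, by a theorem of Lafforgue \cite{Laf12}.

The basic result on extensions is due to Chabert, Echterhoff and Oyono-Oyono \cite{CE,OyoExt,CEO}. Consider an exact sequence
\begin{equation}
\label{eqn-extension}
1 \rightarrow N \rightarrow \Gamma \rightarrow Q \rightarrow 1.
\end{equation}
If $Q$ is in $\BC$, and so is the preimage in $\Gamma$ of \emph{every finite subgroup} of $Q$, then $\Gamma$ is in $\BC$. This says nothing when $Q$ is finite. It is a long-standing problem whether $\BC$ is closed under passing to overgroups of finite index, cf.~\cite{Sch}, and this is the only obstacle to $\BC$ being closed under all extensions.

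A group which contains $G$ with index $n$ embeds into the wreath product $G \wr S_n = G^n \rtimes S_n$. Let $\BCw$ be the class of countable groups $G$ with $G \wr S_n \in \BC$ for all $n \geq 1$. The problem is then whether $\BC = \BCw$. The same device is standard for the Farrell--Jones conjecture, see e.g.\ \cite{BLRR}.

The groups with the Haagerup property lie in $\BCw$, because their wreath products again have this property. For hyperbolic groups there is no such argument, as $G \wr S_2$ is not hyperbolic when $G$ is infinite. If $G$ also has property (T), the $\gamma$-element of $G \wr S_2$ differs from $1$. The methods of \cite{Laf02,MY}, which rely on rapid decay, do not allow arbitrary coefficients. To our knowledge, the conjecture with coefficients was open for $G \wr S_2$ already when $G$ is a general hyperbolic group with property (T). Our first main result settles the problem for all hyperbolic groups:

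\begin{theorem}[see Theorem \ref{theorem-products}]
\label{theorem-intro-products}
Let a countable group $\Gamma$ act properly on a finite product of hyperbolic graphs of bounded valence, possibly permuting the factors. Then $\Gamma \in \BCw$. In particular, the Baum--Connes conjecture with coefficients holds for $G \wr S_n$ for every hyperbolic group $G$ and every $n$, and for every group commensurable with a finite product of hyperbolic groups.
\end{theorem}

Lafforgue's proof for $G$ has two steps. The first, and by far the harder, is a homotopy from $\gamma$ to $1$ through representations whose norms grow with an arbitrarily small exponent \cite{Laf12}. The second, based on an idea of Higson, shows that such a homotopy forces $\gamma$ to act as the identity on $K_*(A \rtimes_r G)$ \cite{Laf10}. We use the first step as a black box. We rewrite it as an equality in the ordinary $K$-homology of certain universal $C^*$-algebras, and then take the $n$-th tensor power of this equality, keeping track of the permutation action.

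Tensor powers with their permutation action were studied in $KK$-theory by Izumi \cite{Izu}, by Chakraborty, Echterhoff, Kranz and Nishikawa \cite{CEKN}, and by Bunke \cite{Bun}. In particular, it is shown in \cite{CEKN} that $A \mapsto A^{\otimes n}$ descends to a functor $KK \rightarrow KK^{S_n}$. We need a functor
\[
\Tn \colon KK^G \rightarrow KK^{G \wr S_n},
\]
and we need to compare it with the non-equivariant one applied to $C^*(G)$. We therefore construct it by a formula on Kasparov cycles, see Theorem \ref{theorem-functor}.

Our second main result removes the hypothesis on finite subgroups from the extension theorem, for all groups obtained from the theorems of Higson--Kasparov and Lafforgue by the usual permanence properties:

\begin{theorem}[see Theorem \ref{theorem-permanence}]
\label{theorem-intro-permanence}
The class $\BCw$ contains the hyperbolic groups and the countable groups with the Haagerup property. It is closed under subgroups, overgroups of finite index, arbitrary extensions and countable increasing unions. It contains every countable group which acts on a tree with vertex stabilisers in $\BCw$.
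\end{theorem}

For example, the conjecture with coefficients holds for any countable group with a finite subnormal series whose factors are hyperbolic or have the Haagerup property. We stress that we do not prove $\BC = \BCw$. Our argument uses the way in which the conjecture is proved for $G$, and not only its validity, so the problem for an arbitrary group in $\BC$ remains open.

In Section \ref{section-preliminaries} we fix the notation and state the results which we take from the literature. In Section \ref{section-tensor-powers} we construct the functor $\Tn$ and describe its effect on distinguished triangles. In Section \ref{section-slow-growth} we treat representations of slow growth and their tensor powers. In Section \ref{section-main} we prove Theorems \ref{theorem-intro-products} and \ref{theorem-intro-permanence}.

\section{Preliminaries}
\label{section-preliminaries}

\subsection{Conventions}

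Groups are countable and discrete, except for the automorphism groups of graphs. A \emph{$G$-algebra} is a separable, trivially graded $C^*$-algebra with an action of $G$. Hilbert modules are countably generated and $\Z/2$-graded. We write $\otimes$ for the minimal tensor product, and $T \equiv T'$ if two adjointable operators differ by a compact one.

A $G$-algebra is \emph{over} a locally compact $G$-space $Z$ if it is equipped with an equivariant nondegenerate homomorphism from $C_0(Z)$ to its central multipliers. It is \emph{proper} if it is over a proper $G$-space.

We view $KK^G$ as a triangulated category \cite{MN}. Its distinguished triangles are those isomorphic to mapping cone triangles. Any extension of $G$-algebras with an equivariant completely positive contractive section yields a distinguished triangle.

\subsection{The assembly map}

We use the following known results.

\begin{theorem}[\cite{MN}]
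\label{theorem-meyer-nest}
For any group $G$ there is a $G$-algebra $\mathsf{N}$ such that:
\begin{enumerate}
\item $\mathsf{N} \otimes D \simeq 0$ in $KK^G$ for every proper $G$-algebra $D$,
\item $\mu_A$ is bijective if and only if $K_*((A \otimes \mathsf{N}) \rtimes_r G) = 0$.
\end{enumerate}
In particular, the algebras $A$ with $\mu_A$ bijective form a thick subcategory of $KK^G$.
\end{theorem}

\begin{theorem}
\label{theorem-known}
\leavevmode
\begin{enumerate}
\item \label{item-known-haagerup} Groups with the Haagerup property are in $\BC$ \cite{HK}.
\item \label{item-known-subgroups} $\BC$ is closed under subgroups \cite{CE} and under countable increasing unions \cite{BMP}.
\item \label{item-known-extensions} If in \eqref{eqn-extension} the group $Q$ and the preimages of all its finite subgroups are in $\BC$, then $\Gamma \in \BC$ \cite{OyoExt,CEO}.
\item \label{item-known-induced} If $A$ is a $G$-algebra over a countable discrete $G$-set whose stabilisers are in $\BC$, then $\mu_A$ is bijective \cite{CE}.
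\end{enumerate}
\end{theorem}

In \eqref{item-known-induced} the algebra $A$ is a direct sum of algebras induced from the stabilisers, so this is the compatibility of \eqref{eqn-assembly} with induction and direct sums.

For trees we use the algebra of Kasparov and Skandalis, whose Dirac element has a one-sided inverse because the Julg--Valette element equals $1$. After a suspension, this reads:

\begin{theorem}[\cite{JV,KS91}, see also \cite{OyoTree}]
\label{theorem-trees}
Let $G$ act on a countable tree with vertex set $\mathcal{T}^0$ and edge set $\mathcal{T}^1$, preserving the two classes of the bipartition of $\mathcal{T}^0$. There is a distinguished triangle $Y' \rightarrow Y \rightarrow Y''$ in $KK^G$ such that $Y'$ is over $\mathcal{T}^1$, $Y''$ is over $\mathcal{T}^0$, and $\C$ is a retract of $Y$.
\end{theorem}

\subsection{The representation ring and the dual coaction}

Write $K^0(P) = KK(P,\C)$. The Kasparov representation ring is
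\[
R(G) := KK^G(\C,\C) = K^0(C^*(G)),
\]
where $C^*(G)$ is the full group $C^*$-algebra. Both sides are described by the same cycles $(H,\pi,F)$, with $\pi$ a unitary representation of $G$.

Let $A$ be a $G$-algebra and $B = A \rtimes_r G$. A class $\alpha \in R(G)$ acts on $K_*(B)$ by the reduced descent of $\id_A \otimes\, \alpha$. Let
\[
\delta \colon B \rightarrow B \otimes C^*(G), \qquad a u_g \mapsto a u_g \otimes u_g,
\]
be the dual coaction. Then the action of $\alpha$ is the composition
\begin{equation}
\label{eqn-action-via-coaction}
K_*(B) \xrightarrow{\delta_*} K_*(B \otimes C^*(G)) \xrightarrow{\id_B \otimes \alpha} K_*(B).
\end{equation}
Indeed, both maps are given by the cycle $(B \otimes H, 1 \otimes F)$ on which $a u_g$ acts by $a u_g \otimes \pi(g)$.

\subsection{Controlled lengths}

A \emph{length} on $G$ is a function $\ell \colon G \rightarrow [0,\infty)$ with $\ell(1) = 0$, $\ell(g^{-1}) = \ell(g)$ and $\ell(gh) \leq \ell(g) + \ell(h)$. It need not be proper. It defines the pseudometric $(y,z) \mapsto \ell(yz^{-1})$ on $G$.

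\begin{defn}
A pseudometric space is \emph{controlled} if there are constants $\lambda$ and $\nu$ with the following property. For each integer $d \geq 1$ the space has a partition into sets of diameter at most $\lambda d$, such that each closed ball of radius $d$ meets at most $\nu$ of them. A length is \emph{controlled} if its pseudometric is.
\end{defn}

This is a form of finite asymptotic dimension with linear control. It is preserved by pulling back a pseudometric along any map, and by finite products with the sum pseudometric.

By a \emph{hyperbolic graph} we mean a connected graph $X$ of bounded valence which is Gromov hyperbolic. We identify it with its set of vertices. Thus there is a constant $\kappa$ such that on any two geodesics from $o$ to $y$ and to $z$ the points at the same distance
\[
r \leq \tfrac{1}{2}\bigl(d_X(o,y) + d_X(o,z) - d_X(y,z)\bigr)
\]
from $o$ are at most $\kappa$ apart.

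\begin{lemma}[cf.~\cite{Roe}]
\label{lemma-hyperbolic-controlled}
A hyperbolic graph $X$ is controlled. Hence for any $o \in X$ the length $\ell(g) = d_X(o,go)$ is controlled on any group of automorphisms of $X$.
\end{lemma}
\begin{proof}
Fix $d$. For each $y \in X$ choose a geodesic from $o$ to $y$, let $k(y) = \lfloor d_X(o,y)/d \rfloor$, and let $p(y)$ be the point of this geodesic at distance $\max(0,(k(y)-1)d)$ from $o$. Partition $X$ by the value of $(k(y),p(y))$. Since $d_X(y,p(y)) \leq 2d$, the parts have diameter at most $4d$.

On a ball of radius $d$ the function $k$ takes at most three values. If $y,z$ lie in this ball and $k(y) = k(z)$, then $d_X(p(y),p(z)) \leq \kappa$ by hyperbolicity. So we can take for $\nu$ three times the maximal size of a ball of radius $\kappa$. The last assertion follows from $\ell(yz^{-1}) = d_X(y^{-1}o,z^{-1}o)$.
\end{proof}

\subsection{Lafforgue's homotopy}

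Let $\ell$ be a length on $G$, let $s > 0$ and $C \geq 0$, and let $B$ be $\C$ or $C[0,1]$. An \emph{$(s,C)$-cycle} over $B$ is a triple $(E,\pi,T)$, where $E$ is a Hilbert $B$-module, $\pi$ is a representation of $G$ by even invertible elements of $\cL(E)$, and $T \in \cL(E)$ is odd, such that
\[
\|\pi(g)\| \leq e^{s\ell(g)+C}, \qquad T^2 \equiv 1, \qquad \pi(g) T \equiv T \pi(g) \qquad \text{for all } g \in G.
\]
Cycles over $C[0,1]$ serve as homotopies. The homotopy classes of $(s,C)$-cycles over $\C$ form a group $KK_{G,s\ell+C}(\C,\C)$, which receives a map from $R(G)$.

For a hyperbolic graph $X$ the group $\Aut(X)$ is locally compact, its vertex stabilisers are compact and open, and it acts properly on $X$. Kasparov and Skandalis constructed its $\gamma$-element \cite{KS03}, and Lafforgue's main technical result is \cite[Th\'eor\`eme 1.2]{Laf12}. We only need their restrictions to countable subgroups:

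\begin{theorem}[Kasparov--Skandalis, Lafforgue]
\label{theorem-lafforgue}
Let $X$ be a hyperbolic graph, let $o \in X$, and let $\ell(g) = d_X(o,go)$. There is a locally compact proper $\Aut(X)$-space $Z$ such that every countable subgroup $G < \Aut(X)$ has a class $\gamma \in R(G)$ with the following properties:
\begin{enumerate}
\item $\gamma$ factors in $KK^G$ through a $G$-algebra over $Z$,
\item for every $s > 0$ there is $C \geq 0$ such that $\gamma$ and $1$ have the same image in $KK_{G,s\ell+C}(\C,\C)$.
\end{enumerate}
\end{theorem}

\section{Tensor powers of Kasparov cycles}
\label{section-tensor-powers}

Let $G$ be a group, let $n \geq 1$, and write $W = G \wr S_n$. For any $G$-algebra $A$ the power $A^{\otimes n}$ is a $W$-algebra. In this section we extend this assignment to a functor $KK^G \rightarrow KK^W$.

\subsection{Notation}

Let $(E,F)$ be a cycle for $KK^G(A,B)$. We always normalise cycles and homotopies so that $F = F^*$ and $\|F\| \leq 1$. The graded exterior power $E^{\otimes n}$ is a $W$-equivariant Hilbert $B^{\otimes n}$-module with a left action of $A^{\otimes n}$. Here $S_n$ acts with the Koszul signs.

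For a homogeneous $T \in \cL(E)$ we write $T_i$ for $T$ acting on the $i$-th factor of $E^{\otimes n}$, again with the Koszul signs. The operators $F_1,\dots,F_n$ are self-adjoint, they anticommute pairwise, and they are permuted by $S_n$.

\subsection{Symmetric partitions of unity}

\begin{defn}
\label{defn-partition}
A \emph{symmetric partition} for $(E,F)$ is a collection of even positive operators $M_1,\dots,M_n \in \cL(E^{\otimes n})$ such that:
\begin{enumerate}
\item \label{item-partition-sum} $\sum_i M_i = 1$, and $\sigma(M_i) = M_{\sigma(i)}$ for all $\sigma \in S_n$,
\item \label{item-partition-compact} $M_i k_i \equiv 0$ for all homogeneous $k \in \cK(E)$,
\item \label{item-partition-central} $[M_i,F_j] \equiv 0$, $[M_i,a_j] \equiv 0$ and $g(M_i) \equiv M_i$ for all $i,j$, all $a \in A$ and all $g \in G^n$.
\end{enumerate}
\end{defn}

We do not ask the $M_i$ to commute with each other. As a result, symmetric partitions form a convex set.

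\begin{lemma}
Every cycle has a symmetric partition.
\end{lemma}
\begin{proof}
Let $\mathcal{S}$ consist of $F$ and of the operators given by a countable dense subset of $A$. By \cite[Lemma 1.4]{Kas} there is an increasing approximate unit $e_1 \leq e_2 \leq \dots$ of $\cK(E)$, consisting of even positive contractions, which is quasicentral for $\mathcal{S}$ and asymptotically $G$-invariant. Passing to a subsequence, we may assume that
\begin{equation}
\label{eqn-summable}
\sum_m \|[e_m,T]\| < \infty, \qquad \sum_m \|g(e_m) - e_m\| < \infty
\end{equation}
for all $T \in \mathcal{S}$ and $g \in G$. Set $e_0 = 0$ and define $e_t$ for real $t \geq 0$ by linear interpolation. Define positive compact operators
\[
c_{i,m} := \int_m^{m+1} e_t^{\otimes (i-1)} \otimes (e_{m+1} - e_m) \otimes e_t^{\otimes (n-i)} \, dt.
\]
By the Leibniz rule, $\sum_i c_{i,m} = e_{m+1}^{\otimes n} - e_m^{\otimes n}$.

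Any sum $R = c_{i,m} + \dots + c_{i,m'}$ satisfies $0 \leq R \leq (1-e_m)_i \leq 1$. Hence
\[
\|RT\|^2 \leq \|T^* R T\| \leq \|T^* (1-e_m)_i T\|
\]
for all $T \in \cL(E^{\otimes n})$. The right hand side tends to $0$ as $m \rightarrow \infty$ if $T$ is compact, and also if $T = k_i$ with $k \in \cK(E)$. The first case shows that
\[
M_i := \sum_{m \geq 0} c_{i,m}
\]
converges strictly, and then \eqref{item-partition-sum} is clear. The second shows that $M_i k_i$ is a norm limit of compact operators, which is \eqref{item-partition-compact}.

For $T \in \mathcal{S}$ we have $\|[c_{i,m},T_j]\| \leq \|[e_m,T]\| + \|[e_{m+1},T]\|$. By \eqref{eqn-summable}, the commutator $[M_i,T_j]$ is a norm convergent sum of compact operators. The same argument applies to $g(M_i) - M_i$. By density, this gives \eqref{item-partition-central}.
\end{proof}

\subsection{The tensor power cycle}

\begin{defn}
Let $(M_i)$ be a symmetric partition for $(E,F)$. Define
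\[
D := \frac{1}{2} \sum_{i=1}^n (M_i F_i + F_i M_i), \qquad F^{(n)} := \chi(D),
\]
where $\chi(t) = \max(-1,\min(1,\sqrt{n}\,t))$.
\end{defn}

\begin{lemma}
\label{lemma-cycle}
The pair $(E^{\otimes n},F^{(n)})$ is a cycle for $KK^W(A^{\otimes n},B^{\otimes n})$. Its class does not depend on the symmetric partition.
\end{lemma}
\begin{proof}
The operator $D$ is odd, self-adjoint and $S_n$-invariant. Since $\chi$ is a real odd function, so is $F^{(n)}$. Moreover, $D \equiv \sum_i M_i F_i$. Let $a = a^1 \otimes \dots \otimes a^n \in A^{\otimes n}$, let $g = (g_1,\dots,g_n) \in G^n$, and set $S = \sum_j F_j$. By \eqref{item-partition-central} and the anticommutation of the $F_j$, we have
\begin{align*}
[D,a] &\equiv \sum_i M_i \,[F_i,a], \\
(g(D) - D)a &\equiv \sum_i M_i \,(g_i(F) - F)_i \, a, \\
(DS + SD - 2)a &\equiv 2\sum_i M_i \,(F^2 - 1)_i \, a.
\end{align*}
In each summand on the right, $M_i$ is multiplied by an elementary tensor whose $i$-th factor is compact. By \eqref{item-partition-compact}, all three expressions are compact. By linearity and continuity this holds for all $a \in A^{\otimes n}$.

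The first two relations pass from $D$ to its powers, and hence to $\chi(D)$. It remains to show that $(\chi(D)^2 - 1)a \equiv 0$. Represent $\cL(E^{\otimes n})/\cK(E^{\otimes n})$ faithfully on a Hilbert space $\mathcal{H}$, and let $\mathcal{H}_0$ be the closed span of $A^{\otimes n}\mathcal{H}$. By the first relation, $D$ preserves $\mathcal{H}_0$. We have $S^2 = \sum_j F_j^2 \leq n$. Thus for $\xi \in \mathcal{H}_0$ the third relation gives
\[
2\|\xi\|^2 = \langle (DS+SD)\xi,\xi \rangle \leq 2\sqrt{n}\,\|D\xi\|\,\|\xi\|.
\]
So the spectrum of $D$ on $\mathcal{H}_0$ does not meet $(-1/\sqrt{n},1/\sqrt{n})$, and $\chi(D)^2 = 1$ on $\mathcal{H}_0$, as required.

Finally, the segment joining two symmetric partitions gives an operator homotopy between the corresponding cycles.
\end{proof}

\subsection{Functoriality}

\begin{theorem}
\label{theorem-functor}
The assignment $(E,F) \mapsto (E^{\otimes n},F^{(n)})$ defines a functor
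\[
\Tn \colon KK^G \rightarrow KK^{G \wr S_n}
\]
which sends a $G$-algebra $A$ to $A^{\otimes n}$ and an equivariant $*$-homomorphism $f$ to $f^{\otimes n}$.
\end{theorem}

Note that $\Tn$ is not additive.

\begin{proof}
The construction commutes with restriction along an equivariant $*$-homomorphism $A' \rightarrow A$, as we can keep the same partition. It also commutes with the pushforward along $f \colon B \rightarrow B'$. Indeed,
\[
(E \otimes_f B')^{\otimes n} = E^{\otimes n} \otimes_{f^{\otimes n}} B'^{\otimes n},
\]
and the operators $M_i \otimes 1$ form a symmetric partition. For condition \eqref{item-partition-compact} here we use that the homomorphism $\cK(E) \rightarrow \cK(E \otimes_f B')$ is nondegenerate.

Apply this to a cycle over $C([0,1],B)$ and to the two evaluation maps. Their $n$-th tensor powers are $W$-equivariantly homotopic. Hence homotopic cycles have the same image, and $\Tn$ is well defined on $KK$-classes. It sends the identity cycle $(A,0)$ to the identity cycle, and by the above
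\begin{equation}
\label{eqn-naturality}
\Tn(f \circ \alpha) = f^{\otimes n} \circ \Tn(\alpha), \qquad \Tn(\alpha \circ f) = \Tn(\alpha) \circ f^{\otimes n}
\end{equation}
whenever $f$ is an equivariant $*$-homomorphism.

Suppose that such an $f$ is invertible in $KK^G$. By \eqref{eqn-naturality}, $\Tn(f^{-1})$ is a two-sided inverse of $f^{\otimes n}$. Applying \eqref{eqn-naturality} to $f \circ (f^{-1} \circ \alpha)$, we get $\Tn(f^{-1} \circ \alpha) = \Tn(f^{-1}) \circ \Tn(\alpha)$. Every morphism of $KK^G$ is a finite composition of equivariant $*$-homomorphisms and of the inverses of those which are invertible in $KK^G$ \cite[\S 6]{Mey}. It follows that $\Tn$ preserves all compositions.
\end{proof}

\subsection{Distinguished triangles}

The next result is only needed for groups acting on trees. The filtration in its proof is the one used in \cite{Izu,CEKN}.

\begin{prps}
\label{prps-triangles}
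Let $Y' \rightarrow Y \rightarrow Y''$ be a distinguished triangle in $KK^G$. Then $Y^{\otimes n}$ lies in the triangulated subcategory of $KK^W$ generated by the algebras
\[
Y_k := \bigoplus_{J \subseteq \{1,\dots,n\},\ |J| = k} Y'^{\otimes J} \otimes Y''^{\otimes J^c}, \qquad 0 \leq k \leq n.
\]
\end{prps}
\begin{proof}
The algebra $Y_k$ is induced from the algebra $Y'^{\otimes k} \otimes Y''^{\otimes(n-k)}$ of the subgroup $(G \wr S_k) \times (G \wr S_{n-k})$. By Theorem \ref{theorem-functor}, the isomorphism classes of $Y_k$ and $Y^{\otimes n}$ only depend on those of $Y'$, $Y$ and $Y''$. We may therefore assume that
\[
Y = \{ (a,b) \in A \oplus C([0,1],Y'') \mid b(0) = f(a) \}
\]
is the mapping cylinder of some $f \colon A \rightarrow Y''$, that $Y \rightarrow Y''$ is the evaluation at $1$, and that $Y'$ is its kernel. Then $Y$ is an algebra over $[0,1]$ and $Y'$ is an algebra over $[0,1)$. The map $\rho(b) = (0, t \mapsto tb)$ is an equivariant completely positive contractive section of $Y \rightarrow Y''$.

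The decomposition $Y = Y' \oplus \rho(Y'')$ is given by completely bounded projections. So $Y^{\otimes n}$ is the direct sum of the closed subspaces $Y'^{\otimes J} \otimes \rho(Y'')^{\otimes J^c}$. The sum $I_k$ of those with $|J| \geq k$ is a $W$-invariant ideal, and $I_k/I_{k+1} \simeq Y_k$. It suffices to find an equivariant completely positive contractive section of $I_k \rightarrow Y_k$. For $k = 0$ we take $\rho^{\otimes n}$, and for $k = n$ there is nothing to do.

Let $0 < k < n$ and $|J| = k$. The function
\[
\varphi_J(t_1,\dots,t_n) := \max\left(0,\; 1 - \frac{\max_{i \notin J}(1-t_i)}{\min_{j \in J}(1-t_j)}\right)
\]
is continuous on $[0,1)^J \times [0,1]^{J^c}$ with values in $[0,1]$. It is thus a central multiplier of the ideal $Y'^{\otimes J} \otimes Y^{\otimes J^c}$. It equals $1$ where $t_i = 1$ for all $i \notin J$, so $\varphi_J \cdot (\id^{\otimes J} \otimes \rho^{\otimes J^c})$ is a completely positive contractive section over the $J$-th summand of $Y_k$. It vanishes unless $t_i > t_j$ for all $i \notin J$ and $j \in J$, so the sections for distinct $J$ have orthogonal ranges. Their sum is the required section.
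\end{proof}

\section{Representations of slow growth}
\label{section-slow-growth}

Throughout this section $G$ is a group with a length $\ell$.

\subsection{Negligible classes}

\begin{defn}
For $s > 0$ and $C \geq 0$ let $P_{s,C}(G)$ be the universal unital $C^*$-algebra generated by elements $x_g$, $g \in G$, subject to
\[
x_1 = 1, \qquad x_g x_h = x_{gh}, \qquad \|x_g\| \leq e^{s\ell(g)+C}.
\]
Let $q \colon P_{s,C}(G) \rightarrow C^*(G)$ be the surjection $x_g \mapsto u_g$. A class $\alpha \in R(G)$ is \emph{$\ell$-negligible} if for every $s > 0$ there is $C \geq 0$ such that $q^*\alpha = 0$ in $K^0(P_{s,C}(G))$.
\end{defn}

For $C' \geq C$ there is a surjection $P_{s,C'}(G) \rightarrow P_{s,C}(G)$. So $\alpha$ is $\ell$-negligible if and only if for every $s > 0$ it vanishes in
\[
R_s(G) := \varinjlim_C K^0(P_{s,C}(G)).
\]

The operator of an $(s,C)$-cycle need not commute with the adjoints $\pi(g)^*$ modulo compacts. Hence such a cycle need not be a cycle for $K^0(P_{s,C}(G))$. This can be repaired at the cost of increasing $C$:

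\begin{lemma}
\label{lemma-straightening}
The map $R(G) \rightarrow R_s(G)$ factors through $KK_{G,s\ell+C}(\C,\C)$ for every $C$. In particular, in Theorem \ref{theorem-lafforgue} the class $\gamma - 1$ is $\ell$-negligible.
\end{lemma}
\begin{proof}
Let $(E,\pi,T)$ be an $(s,C)$-cycle over $B = \C$ or $C[0,1]$. Write $E = E_0 \oplus E_1$ and $\pi = \pi_0 \oplus \pi_1$. The component $u \colon E_0 \rightarrow E_1$ of $T$ is invertible modulo compacts. So the convex set of positive invertible $a \in \cL(E_0)$ with $a \equiv (u^*u)^{1/2}$ is non-empty. Choose such an $a$ and set
\[
w := u a^{-1}, \qquad F := \begin{pmatrix} 0 & w^* \\ w & 0 \end{pmatrix}, \qquad \pi'(g) := a\pi_0(g)a^{-1} \oplus \pi_1(g).
\]
Modulo compacts, $w$ is unitary and intertwines the two summands of $\pi'$. Therefore $F^2 \equiv 1$ and $[F,\pi'(g)] \equiv 0$. Since $F = F^*$, we also have $[F,\pi'(g)^*] \equiv 0$. Finally, $\|\pi'(g)\| \leq e^{s\ell(g)+C'}$ with $C' = C + \log(\|a\|\|a^{-1}\|)$. Thus $(E,\pi',F)$ is a cycle for $KK(P_{s,C'}(G),B)$.

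For $B = \C$ we obtain a class in $R_s(G)$. The case $B = C[0,1]$, applied to a constant homotopy and a segment of choices of $a$, shows that this class does not depend on $a$. Applied to a general homotopy, it shows that the class only depends on the homotopy class of $(E,\pi,T)$. For a cycle coming from $R(G)$ we can take $a = 1$, and then the construction changes nothing.
\end{proof}

\subsection{The Higson--Lafforgue criterion}

The following is a version of the argument of Higson and Lafforgue \cite{Laf10}. We include a proof, since we need it for negligible classes as defined above.

\begin{prps}
\label{prps-criterion}
Let $\ell$ be controlled and let $\alpha \in R(G)$ be $\ell$-negligible. Then $\alpha$ acts by zero on $K_*(A \rtimes_r G)$ for every $G$-algebra $A$.
\end{prps}
\begin{proof}
Let $B = A \rtimes_r G$, and let $B_0 \subset B$ be the dense subalgebra of finite sums $f = \sum f_g u_g$. For given $s$ and $C$ consider the algebra homomorphism
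\[
\Delta \colon B_0 \rightarrow B \otimes P_{s,C}(G), \qquad \sum f_g u_g \mapsto \sum f_g u_g \otimes x_g.
\]
It satisfies $(\id \otimes q)\circ\Delta = \delta$. Let $\lambda$ and $\nu$ be the control constants of $\ell$. We claim that if $f_g = 0$ whenever $\ell(g) > d$, for an integer $d \geq 1$, then
\begin{equation}
\label{eqn-estimate}
\|\Delta(f)\| \leq \sqrt{\nu}\; e^{2C + s(2\lambda+1)d}\, \|f\|.
\end{equation}

Choose a covariant representation $(\phi,U)$ of $(A,G)$ on a Hilbert space $H$ with $\phi$ faithful, and represent $P_{s,C}(G)$ faithfully on $H'$. Then $B \otimes P_{s,C}(G)$ acts faithfully on $\ell^2(G,H \otimes H')$ by
\[
\bigl((a u_g \otimes x)\xi\bigr)(y) = (\phi(a)U_g \otimes x)\,\xi(g^{-1}y).
\]
Take a partition of $G$ for the scale $d$. Let $\Omega$ be one of its parts, let $z \in \Omega$, and let $\Omega^+$ be the union of the closed balls of radius $d$ centred in $\Omega$. For a function $\xi$ on $G$ set $(V\xi)(y) = (1 \otimes x_{yz^{-1}})\xi(y)$. Since $x_g = x_{yz^{-1}} \, x_{g^{-1}yz^{-1}}^{-1}$, for $\xi$ supported in $\Omega$ we have
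\[
\Delta(f)\xi = V (f \otimes 1) V^{-1}\xi,
\]
and this vector is supported in $\Omega^+$. On vectors supported in $\Omega$ the norm of $V^{-1}$ is at most $e^{s\lambda d + C}$. On vectors supported in $\Omega^+$ the norm of $V$ is at most $e^{s(\lambda+1)d+C}$. Now write an arbitrary $\xi$ as the sum of its restrictions $\xi_\Omega$. Each point of $G$ lies in at most $\nu$ of the sets $\Omega^+$, so
\[
\|\Delta(f)\xi\|^2 \leq \nu \sum_\Omega \|\Delta(f)\xi_\Omega\|^2 \leq \nu\, e^{4C + 2s(2\lambda+1)d}\,\|f\|^2\,\|\xi\|^2.
\]
This proves \eqref{eqn-estimate}.

Replacing $A$ by its suspension, we see that it suffices to treat $K_1(B)$. Take a class in $K_1(B)$. After replacing $A$ by a matrix algebra over it, we can represent this class by an element $v \in 1 + B_0$ which is invertible in the unitisation of $B$. Choose $v' \in 1 + B_0$ such that $f = 1 - vv'$ and $f' = 1 - v'v$ have norm at most $1/2$. Choose an integer $d \geq 1$ bounding $\ell$ on the supports of $f$ and $f'$. Next choose $s > 0$ with $e^{s(2\lambda+1)d} < 2$. Finally, choose $C$ with $q^*\alpha = 0$ in $K^0(P_{s,C}(G))$.

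Applying \eqref{eqn-estimate} to $f^m$ at the scale $md$, we get
\[
\|\Delta(f)^m\| \leq \sqrt{\nu}\,e^{2C} \left(\tfrac{1}{2}e^{s(2\lambda+1)d}\right)^m.
\]
So the spectral radius of $\Delta(f)$ is less than $1$, and the same holds for $\Delta(f')$. Thus $\Delta(v)$ is invertible in the unitisation of $B \otimes P_{s,C}(G)$. By \eqref{eqn-action-via-coaction}, the class $\alpha$ sends $[v]$ to
\[
(\id_B \otimes\, \alpha)\,(\id_B \otimes\, q)_*[\Delta(v)] = (\id_B \otimes\, q^*\alpha)[\Delta(v)] = 0. \qedhere
\]
\end{proof}

\subsection{Tensor powers of negligible classes}

Define a length on $W = G \wr S_n$ by
\[
\ell_n\bigl((g_1,\dots,g_n)\sigma\bigr) := \ell(g_1) + \dots + \ell(g_n).
\]

\begin{prps}
\label{prps-negligible-powers}
If $\ell$ is controlled, then so is $\ell_n$. If $\gamma \in R(G)$ and $\gamma - 1$ is $\ell$-negligible, then $\Tn(\gamma) - 1 \in R(W)$ is $\ell_n$-negligible.
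\end{prps}
\begin{proof}
For $\sigma,\tau \in S_n$ and $g,h \in G^n$ we have $\ell_n(\sigma g (\tau h)^{-1}) = \sum_i \ell(g_i h_i^{-1})$. So the pseudometric of $\ell_n$ is pulled back from the sum pseudometric on $G^n$ along $\sigma g \mapsto g$. This gives the first assertion.

For the second, let $P$ be any separable unital $C^*$-algebra. We apply Theorem \ref{theorem-functor} to the trivial group, and then view an $S_n$-equivariant cycle as a cycle for the crossed product. This gives a map of sets
\[
\theta_P \colon K^0(P) \rightarrow KK^{S_n}(P^{\otimes n},\C) \rightarrow K^0(P^{\otimes n} \rtimes S_n)
\]
which is natural in $P$. Write $P = P_{s,C}(G)$. We have a commutative square
\begin{equation}
\label{eqn-square}
\begin{array}{ccc}
P_{s,nC}(W) & \xrightarrow{\quad j' \quad} & P^{\otimes n} \rtimes S_n \\[2pt]
{\scriptstyle q_W}\big\downarrow & & \big\downarrow{\scriptstyle q^{\otimes n} \rtimes S_n} \\[2pt]
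C^*(W) & \xrightarrow{\quad j \quad} & C^*(G)^{\otimes n} \rtimes S_n,
\end{array}
\end{equation}
where $j'$ sends the generator indexed by $w = (g_1,\dots,g_n)\sigma$ to $(x_{g_1} \otimes \dots \otimes x_{g_n})u_\sigma$, and $j$ is defined similarly. The map $j'$ exists because this element has norm at most $e^{s\ell_n(w) + nC}$.

We claim that $\Tn(\alpha) = j^*\theta_{C^*(G)}(\alpha)$ for all $\alpha \in R(G)$. Indeed, let $(H,\pi,F)$ represent $\alpha$. A symmetric partition for it as a cycle for $KK(C^*(G),\C)$ commutes modulo compacts with all the $\pi(g)_j$. It is therefore also a symmetric partition for it as a cycle for $KK^G(\C,\C)$. With this choice both sides of the claim are the same cycle.

Given $s > 0$, choose $C$ with $q^*\gamma = q^*1$. By the claim, the square \eqref{eqn-square} and the naturality of $\theta$, we have
\[
q_W^*\Tn(\gamma) = j'^*\theta_P(q^*\gamma) = j'^*\theta_P(q^*1) = q_W^*\Tn(1) = q_W^*1. \qedhere
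\]
\end{proof}

\section{Wreath products and extensions}
\label{section-main}

\subsection{Groups acting on products of hyperbolic graphs}

An action of $\Gamma$ on a product $X_1 \times \dots \times X_r$ of graphs \emph{possibly permuting the factors} is an action in which each element acts by a permutation of the factors together with graph isomorphisms between the corresponding factors. It is \emph{proper} if the stabilisers of the vertices are finite.

\begin{theorem}
\label{theorem-products}
Let a countable group $\Gamma$ act properly on a finite product $X$ of hyperbolic graphs, possibly permuting the factors. Then $\Gamma \in \BCw$.
\end{theorem}
\begin{proof}
The group $\Gamma \wr S_m$ acts properly on $X^m$, possibly permuting the factors. So it suffices to show that $\Gamma \in \BC$.

Call a pair $(G,Z)$, consisting of a group and a locally compact $G$-space, \emph{good} if there are a controlled length $\ell$ on $G$ and a class $\gamma \in R(G)$ such that $\gamma$ factors through a $G$-algebra over $Z$ and $\gamma - 1$ is $\ell$-negligible. Good pairs are preserved by the following operations.
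\begin{itemize}
\item \emph{Wreath products.} If $(G,Z)$ is good, then so is $(G \wr S_n, Z^n)$. Take $\ell_n$ and $\Tn(\gamma)$. If $\gamma$ factors through an algebra $D$ over $Z$, then by Theorem \ref{theorem-functor} the class $\Tn(\gamma)$ factors through $D^{\otimes n}$, which is over $Z^n$. The other conditions are Proposition \ref{prps-negligible-powers}.
\item \emph{Products.} If $(G,Z)$ and $(G',Z')$ are good, then so is $(G \times G', Z \times Z')$. Take the sum of the lengths and the exterior product of $\gamma$ and $\gamma'$. The condition on negligibility follows by pulling back the equality $q^*\gamma \otimes q^*\gamma' = q^*1 \otimes q^*1$ along
\[
P_{s,C+C'}(G \times G') \rightarrow P_{s,C}(G) \otimes P_{s,C'}(G').
\]
\item \emph{Restriction.} If $(G,Z)$ is good and $H \rightarrow G$ is a homomorphism, then $(H,Z)$ is good. Pull back $\ell$ and $\gamma$, and use the induced map $P_{s,C}(H) \rightarrow P_{s,C}(G)$.
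\end{itemize}

Collect the isomorphic factors to write $X = X_1^{n_1} \times \dots \times X_r^{n_r}$. The action of $\Gamma$ is then a homomorphism
\[
\Gamma \rightarrow L := \prod_{i=1}^r \Aut(X_i) \wr S_{n_i}.
\]
Since $\Gamma$ is countable, its image lies in $\prod_i G_i \wr S_{n_i}$ for some countable subgroups $G_i < \Aut(X_i)$. Let $Z_i$ be the proper $\Aut(X_i)$-space of Theorem \ref{theorem-lafforgue}. By that theorem and Lemmas \ref{lemma-hyperbolic-controlled} and \ref{lemma-straightening}, each $(G_i,Z_i)$ is good. Hence $(\Gamma,Z)$ is good, where $Z = \prod_i Z_i^{n_i}$.

The group $L$ acts properly on $Z$. The stabiliser in $L$ of a vertex of $X$ is open and has finite preimage in $\Gamma$, so every compact subset of $L$ has finite preimage. Thus $\Gamma$ acts properly on $Z$. We have found a controlled length on $\Gamma$ and a class $\gamma \in R(\Gamma)$ which factors through a proper $\Gamma$-algebra $D$, with $\gamma - 1$ negligible.

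Let $A$ be a $\Gamma$-algebra and let $\mathsf{N}$ be as in Theorem \ref{theorem-meyer-nest}. By Proposition \ref{prps-criterion}, the class $\gamma$ acts as the identity on $K_*((A \otimes \mathsf{N}) \rtimes_r \Gamma)$. This action factors through $K_*((A \otimes \mathsf{N} \otimes D) \rtimes_r \Gamma) = 0$. Therefore $K_*((A \otimes \mathsf{N}) \rtimes_r \Gamma) = 0$, and $\mu_A$ is bijective.
\end{proof}

A finite product of hyperbolic groups acts properly on the product of their Cayley graphs. So it lies in $\BCw$, and by Theorem \ref{theorem-permanence} below so does any group commensurable with it. This gives Theorem \ref{theorem-intro-products}.

\begin{exmpl}
The groups obtained include torsion-free ones which permute the factors. Let $G$ be a torsion-free cocompact lattice in $Sp(m,1)$, $m \geq 2$. It is hyperbolic, residually finite and has property (T). Passing to a subgroup of finite index, we may assume that there is a surjection $\psi \colon G \rightarrow \Z/p$ for some prime $p$. Let $\tau \in S_p$ be a $p$-cycle and set
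\[
\Gamma := \bigl\{ (g_1,\dots,g_p)\tau^k \;\big|\; \psi(g_1) + \dots + \psi(g_p) = k \bmod p \bigr\} < G \wr S_p.
\]
If $k \neq 0 \bmod p$, then the $p$-th power of such an element lies in $G^p$ and $\psi$ takes the value $k$ on each of its coordinates. Hence $\Gamma$ is torsion-free. It has property (T), it is not hyperbolic, and by Theorem \ref{theorem-products} it lies in $\BC$.
\end{exmpl}

\subsection{Permanence properties}

\begin{theorem}
\label{theorem-permanence}
The class $\BCw$ contains the hyperbolic groups and the groups with the Haagerup property. A countable group $\Gamma$ lies in $\BCw$ in each of the following cases:
\begin{enumerate}
\item \label{item-subgroup} $\Gamma$ is a subgroup of a group in $\BCw$,
\item \label{item-union} $\Gamma$ is an increasing union of subgroups in $\BCw$,
\item \label{item-overgroup} $\Gamma$ has a subgroup of finite index in $\BCw$,
\item \label{item-extension} $\Gamma$ is an extension \eqref{eqn-extension} with $N, Q \in \BCw$,
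\item \label{item-tree} $\Gamma$ acts on a tree with vertex stabilisers in $\BCw$.
\end{enumerate}
\end{theorem}
\begin{proof}
Hyperbolic groups are covered by Theorem \ref{theorem-products}. If $G$ acts metrically properly by affine isometries on a Hilbert space $H$, then so does $G \wr S_n$ on $H^{\oplus n}$. So the groups with the Haagerup property are covered by Theorem \ref{theorem-known}\eqref{item-known-haagerup}. The operation $G \mapsto G \wr S_n$ preserves inclusions and increasing unions, so \eqref{item-subgroup} and \eqref{item-union} follow from Theorem \ref{theorem-known}\eqref{item-known-subgroups}.

For \eqref{item-overgroup}, let $G < \Gamma$ have index $m$. The group of automorphisms of $\Gamma$ as a right $G$-set is isomorphic to $G \wr S_m$, and left translation embeds $\Gamma$ into it. Hence
\begin{equation}
\label{eqn-wreath-embedding}
\Gamma \wr S_n \hookrightarrow (G \wr S_m) \wr S_n \hookrightarrow G \wr S_{mn},
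\end{equation}
and we apply Theorem \ref{theorem-known}\eqref{item-known-subgroups}.

For \eqref{item-extension}, consider the exact sequence
\[
1 \rightarrow N^n \rightarrow \Gamma \wr S_n \rightarrow Q \wr S_n \rightarrow 1.
\]
The quotient is in $\BC$. The preimage of a subgroup of finite order $m$ contains $N^n$ with index $m$. As above, it embeds into $N^n \wr S_m < N \wr S_{nm}$, so it is in $\BC$. We conclude by Theorem \ref{theorem-known}\eqref{item-known-extensions}. In particular, $\BCw$ is closed under finite products.

For \eqref{item-tree}, pass to a countable invariant subtree and subdivide each edge. The action now preserves the bipartition. By \eqref{item-subgroup} and \eqref{item-overgroup}, all the stabilisers of vertices and edges are in $\BCw$. Let $Y' \rightarrow Y \rightarrow Y''$ be the triangle of Theorem \ref{theorem-trees}, let $W = \Gamma \wr S_n$, and let $A$ be a $W$-algebra. By Theorem \ref{theorem-functor}, the algebra $\C = \Tn(\C)$ is a retract of $Y^{\otimes n}$. By Proposition \ref{prps-triangles}, $A$ therefore lies in the thick subcategory of $KK^W$ generated by the algebras $A \otimes Y_k$.

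Each $A \otimes Y_k$ is over the discrete $W$-set $(\mathcal{T}^0 \sqcup \mathcal{T}^1)^n$. The stabiliser of a point of this set contains with finite index a product of $n$ stabilisers of vertices or edges. So it is in $\BCw$ by \eqref{item-extension} and \eqref{item-overgroup}. By Theorem \ref{theorem-known}\eqref{item-known-induced} the assembly map is bijective for each $A \otimes Y_k$. By Theorem \ref{theorem-meyer-nest} it is bijective for $A$.
\end{proof}

\begin{cor}
The Baum--Connes conjecture with coefficients holds for:
\begin{enumerate}
\item every countable group with a finite subnormal series whose factors are hyperbolic or have the Haagerup property,
\item every permutational wreath product $\bigl(\bigoplus_I G\bigr) \rtimes H$, where $G, H \in \BCw$ and $I$ is a countable $H$-set.
\end{enumerate}
\end{cor}
\begin{proof}
The first assertion follows from Theorem \ref{theorem-permanence}\eqref{item-extension} by induction on the length of the series. For the second, $\bigoplus_I G$ is an increasing union of finite powers of $G$, so we apply parts \eqref{item-union} and \eqref{item-extension} of the same theorem.
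\end{proof}

\end{document}
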